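\documentclass[11pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{summary}[theorem]{Summary}
\newtheorem{thm}{Main Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{sthm}[thm]{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{theorem-non}{Theorem}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbf Z}
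\newcommand{\Q}{\mathbf Q}
\newcommand{\N}{\mathbf N}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\gp}{\mathrm{gp}}

\title[Linearly reductive quotient singularities]{Functorial resolution of linearly reductive quotient singularities, and regular centres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We resolve diagonalizable quotient singularities, in any characteristic, by a functorial sequence of blow-ups in regular, normally flat centres. We deduce a functorial resolution of quotient singularities by linearly reductive groups of any dimension, in positive and mixed characteristic. We also show that a functorial resolution with regular centres for all tame finite groups would resolve every projective variety over $\overline{\mathbf F}_p$.
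\end{abstract}

\maketitle
\tableofcontents

Buonerba \cite{Bu} constructed an \'etale-functorial resolution of quasi-projective varieties with tame quotient singularities over an algebraically closed field. Bergh and Rydh independently obtained a more general statement.

\begin{theorem-non}[\cite{BR}, Theorem E]
A variety over a perfect field which is \'etale locally the quotient of a smooth scheme by a finite linearly reductive group scheme is resolved by a sequence of blow-ups, functorial for smooth morphisms and field extensions.
\end{theorem-non}

For groups of positive dimension, Edidin and Rydh \cite{ER} resolve the stable good moduli space of a smooth stack. The stack must be given globally, and the resolution depends on it. W{\l}odarczyk \cite{Wl} resolves locally toric varieties over a field functorially, by normalized blow-ups of filtered centres. Resolution in characteristic large compared with the dimension is reported in \cite{JS}; here the characteristic and the dimension are unrelated.

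In \cite{Bu,BR,ER,Wl} the centres on the variety are not required to be regular subschemes, as they are in Hironaka's theorem. Bierstone and Milman \cite{BM1} obtain regular, normally flat centres for toric and toroidal varieties over a perfect field, where global divisors tie the local structures together. Their introduction states that their general algorithm can be adapted to locally toric varieties. W{\l}odarczyk \cite{Wl} later pointed out that maximal contact, on which that algorithm rests, can fail for locally binomial varieties.

All schemes below are Noetherian and quasi-excellent. A finite group is \emph{tame} if its order is invertible. We say that $X$ has \emph{linearly reductive quotient singularities} if it has an \'etale cover by schemes $\Spec R$ with $R=A^G$, where $A$ is a regular $R$-algebra of finite type and the $R$-group scheme $G$ is an extension of a tame finite group by a diagonalizable group of finite type. Over a separably closed field of characteristic $p>0$ these are all the linearly reductive algebraic groups, by Nagata's theorem \cite[IV, \S3, 3.6]{DG}. If each $G$ is diagonalizable we speak of \emph{diagonalizable quotient singularities}. These include tame abelian quotients, quotients by $\mu_{p^n}$, and locally toric singularities.

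\begin{mthm}[\ref{main}]
\leavevmode
\begin{itemize}
\item[(a)] If $X$ has diagonalizable quotient singularities, it is resolved by a sequence of blow-ups in regular, normally flat centres lying over $\Sing X$. If $X$ is closed in a regular scheme, the same centres give an embedded resolution.
\item[(b)] If $X$ has linearly reductive quotient singularities, there is a projective birational morphism $M(X)\to X$ from a regular scheme, which is an isomorphism over the regular locus.
\end{itemize}
In both cases the preimage of $\Sing X$ is a simple normal crossings divisor, and the construction commutes with all regular morphisms.
\end{mthm}

Part (b) contains Buonerba's theorem, and needs no base field, no global presentation and no finiteness of the groups. One would like the conclusion of (a) under the hypothesis of (b). We do not prove this. We show instead that it would solve the general problem.

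\begin{theorem-non}[\ref{universal}]
Fix $\ell\geq3$ prime to $p$. Suppose that over $\overline{\mathbf F}_p$ the quotients $V/G$, with $G$ tame and having an abelian normal subgroup of index $\ell$, are resolved by \'etale-functorial sequences of blow-ups in regular centres. Then every projective variety over $\overline{\mathbf F}_p$ has a resolution of singularities.
\end{theorem-non}

The proof of the Main Theorem has two steps. The first, \ref{step1}, makes the stabilizers diagonalizable on a canonical regular stack over $X$, analogous to those of Vistoli \cite{Vi} and Satriano \cite{Sa1,Sa2}. It combines Buonerba's first step and the divisorialification of \cite{BR} with the saturated blow-ups of \cite{ER}.

The second step, \ref{step2}, runs the characteristic zero algorithm on toric varieties over $\Q$ and pulls the result back along local charts. For a given logarithmic structure this idea is in \cite{Ni,IT}. Here no such structure is given, and the point is to prove that the centres do not depend on the chart. Two charts differ by a substitution of Cox coordinates \cite{Co}. These substitutions have a parameter space which is smooth over $\Z$, so functoriality in characteristic zero forces the centres to agree in every characteristic.

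We prove nothing about wild finite groups, and we leave open the existence of regular centres when $\ell=2$.

\section{Generalities}

\subsection{Tame group actions}
A family of effective Cartier divisors on a regular scheme is \emph{snc} if, at each point, the equations of the members through it are part of a regular system of parameters.

\begin{lemma}\label{fixed}
Let $\Gamma$ be a diagonalizable group or a tame finite group, acting on a regular ring $A$. The fixed scheme is regular, and its conormal space at a point is the sum of the non-trivial isotypic components of the cotangent space. In particular, an snc family cut out by invariant functions remains snc on the fixed scheme.
\end{lemma}

\begin{proof}
Write $A=A^\Gamma\oplus A^-$. The ideal $I$ of the fixed scheme is generated by $A^-$. At a prime $\mathfrak p\supset I$, choose elements of $A^-$ giving a basis of the non-trivial part of the cotangent space. The projection of $\mathfrak p^2$ to $A^-$ lies in $\mathfrak pI$, so they generate $I$ at $\mathfrak p$ by Nakayama's lemma.
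\end{proof}

\subsection{Toric local rings}
A \emph{toric monoid} is a finitely generated saturated submonoid $P$ of a lattice $P^\gp$.

\begin{definition}
A full chart of a local ring $(S,\m,k)$ is a multiplicative map $\alpha:P\to S$, from a toric monoid of rank $\dim S$, such that $\alpha(P\setminus0)$ generates $\m$. If one exists, $S$ is called toric. A chart of a scheme $U$ is a morphism $U\to\Spec\Z[P]$, with $P$ toric, which makes $U$ log regular in the sense of \cite{Ka}.
\end{definition}

Explicitly, let $S$ be a local ring of $U$, let $F\subset P$ be the face mapping to units, and write $P+F^\gp=\bar P\times F^\gp$. Log regularity says that $\bar P\to S$ extends to a full chart $\bar P\times\N^a\to S$. The chart then factors as
\begin{equation}\label{factor}
\Spec S\to\Spec\Z[\bar P\times\N^a]\times\Spec\Z[F^\gp]\to\Spec\Z[P],
\end{equation}
and the second map is smooth. The composite of a regular morphism with a chart is a chart.

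\begin{fact}[\cite{Ka}, 3.2, 4.1, 7.1--7.3, 8.2]\label{kato}
Given a full chart, $\hat S=k[[P]]$ if $k$ has characteristic zero. Otherwise $\hat S=C[[P]]/(\theta)$, where $C$ is a Cohen ring and $\theta$ has constant term $p$. The ring $S$ is normal and Cohen--Macaulay. Log regularity passes to generizations and to log smooth schemes over $U$. The preimage in $U$ of an orbit closure $\Spec\Z[F]$ has the expected codimension and has $F$ as a chart.
\end{fact}

Thus $S$ is regular exactly when the monoid of a full chart is free. A full chart at a point extends to a chart of a neighbourhood: remove the closures of the singular loci of the strata, and of their components of the wrong codimension. By quasi-excellence and \ref{kato} these miss the point.

\begin{lemma}\label{tor}
If $U\to\Spec\Z[P]$ is a chart and $N$ is a $P^\gp$-graded $\Z[P]$-module without $\Z$-torsion, then $\Tor_1^{\Z[P]}(N,\cO_U)=0$.
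\end{lemma}

\begin{proof}
We may assume that $N$ is finitely generated and, by \eqref{factor}, that we have a full chart of a complete local ring. In residue characteristic zero the chart is flat. Otherwise $C[[P]]$ is flat over $\Z[P]$, and $\theta$ acts injectively on $N\otimes_{\Z[P]}C[[P]]=\prod_aN_a\otimes C$, as one sees on terms of lowest degree.
\end{proof}

\begin{lemma}\label{graded}
Let $A$ be a regular $\Z^r$-graded ring, finitely generated over a local ring $S=A_0$. Then $S$ is toric. If homogeneous elements $t_i$ define an snc family, there is a full chart in which each ideal $t_iA\cap S$ is generated by monomials.
\end{lemma}

\begin{proof}
Let $\n$ be the largest proper homogeneous ideal. Then $A/\n=k[K]$, where $K\subset\Z^r$ is the group of degrees of homogeneous units. Choose such units $u_m$ multiplicatively in $m\in K$. Choose homogeneous $y_1,\dots,y_s$, including the non-invertible $t_i$, which give a basis of $\n/\n^2$. By regularity $\gr_\n A=k[K][y]$. Put
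$$P=\{a\in\N^s:\deg y^a\in K\},\qquad\alpha(a)=y^a/u_{\deg y^a}.$$
The filtration $\n^j\cap S$ has a finitely generated Rees algebra, so it defines the $\m$-adic topology and $\dim\gr S=\dim S$. The initial forms of the $\alpha(a)$ are a basis of $\gr S=k[P]$. Since ideals of $S$ are closed, $\alpha(P\setminus0)$ generates $\m$, and the $\alpha(a)$ with $a_i>0$ generate $y_iA\cap S$.
\end{proof}

\subsection{Stacks with quotient singularities}

\begin{definition}
A model of $X$ is a regular algebraic stack $\pi:\cX\to X$ with the following property. \'Etale locally on $X=\Spec R$ there is a torsor $[\Spec A/T]\to\cX$ under a tame finite group $H$, where $T$ is a split torus, $A$ is of finite type over $R$, and $R=(A^T)^H$. The model is small if $\pi$ is an isomorphism over an open set whose preimage is big, that is, has complement of codimension at least two.
\end{definition}

A model has affine diagonal over $X$, and $\pi$ is a good moduli space \cite{Al}. In particular $\pi$ is closed and surjective. Models and small models are stable under regular base change.

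Linearly reductive quotient singularities have models \'etale locally, namely $[\Spec A/G]$. Indeed, embed the diagonalizable subgroup $D\subset G$ in a torus $T$; then $(\Spec A\times T)/D$ is affine, and is regular by flat descent.

\begin{lemma}\label{unique}
Two small models of $X$ are isomorphic over $X$, and the isomorphism is unique up to a unique $2$-isomorphism.
\end{lemma}

\begin{proof}
The scheme $X$ is normal. The fibre of a model over a point of codimension one is cut out locally by a uniformizer, so a small model is an isomorphism near that point. Hence the two models have a common big open set. It suffices to show that an $X$-morphism from a big open $\mathcal U$ of a regular stack $\mathcal Z$ to a model extends uniquely to $\mathcal Z$.

Isomorphisms between extensions extend uniquely, because the diagonal is affine. So existence is local, and we may take $\mathcal Z$ to be a strictly henselian local scheme. On $\mathcal U$ all $H$-torsors are trivial by purity, and all $T$-torsors are trivial by factoriality. The morphism therefore lifts to the affine scheme $\Spec A$, and the lift extends.
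\end{proof}

Let $\alpha:P\to S$ be a full chart. The primitive equations $\nu_1,\dots,\nu_n$ of the facets of $P$ embed $L=P^\gp$ in $\Z^n$, with $P=L\cap\N^n$. Put $\Xi=\Z^n/L$ and $D=\Spec\Z[\Xi]$. The \emph{Cox ring} and the \emph{Cox stack} of $\alpha$ are
$$A=S\otimes_{\Z[P]}\Z[x_1,\dots,x_n],\qquad\cS=[\Spec A/D].$$
The ring $A$ is $\Xi$-graded, $A_0=S$, and $\n=(x_1,\dots,x_n)$ is its largest proper homogeneous ideal, with $A/\n=k$. Since the $\nu_i$ are primitive, any $n-1$ of the degrees of the $x_i$ generate $\Xi$.

\begin{lemma}\label{cox}
We have $\gr_\n A=k[x_1,\dots,x_n]$ and $\Pic\cS=\Xi$, and $\cS$ is a small model of $\Spec S$.
\end{lemma}

\begin{proof}
By \ref{tor}, applied to the modules $\Z[x]/(x_1,\dots,x_i)$, the $x_i$ form a regular sequence. This gives the first formula and shows that $A_\n$ is regular. The map $\Spec A_\n\to\cS$ is faithfully flat, so $\cS$ is regular. The second formula is the graded Nakayama lemma.

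Take $a\in P$ in the relative interior of the $i$-th facet. Inverting $\alpha(a)$ inverts exactly the $x_j$ with $j\neq i$, and makes $\Spec A\to\Spec S$ a $D$-torsor. So $\cS\to\Spec S$ is an isomorphism over an open set whose preimage is the complement of $\bigcup_{i\neq j}V(x_i,x_j)$.
\end{proof}

\subsection{Reflections}
To construct small models in general we must divide by reflections. A \emph{reflection} of $S$ is a non-trivial automorphism which is the identity modulo a prime of height one. For lattice reflections, type II below, the argument is that of \cite[VI, \S3.4]{Bo}; compare \cite{CGS}.

\begin{proposition}\label{reflections}
Let a tame finite group $H$ act faithfully on a strictly henselian toric local ring $S$, and trivially on its residue field $k$. If $H$ contains a reflection, then $S^{H_0}$ is toric for some normal subgroup $H_0\neq1$.
\end{proposition}

\begin{proof}
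By \ref{unique}, $H$ acts on $\cS$, hence on $\Xi=\Pic\cS$. Consider the classes of $D$-torsors on $\cS$ whose associated map $\Xi\to\Pic\cS$ is the identity. They form a principal homogeneous space under $\Ext^1(\Xi,S^*)$, and each comes from the Cox ring of a chart $u\alpha$ with $u\in\Hom(L,S^*)$. This $\Ext$ group is killed by a power of the characteristic exponent $p$ of $k$, so $H$ fixes one of the classes. After changing $\alpha$, each $h\in H$ lifts to an automorphism of $A$ taking $A_\chi$ to $A_{h\chi}$.

Put $\bar A=\gr_\n A\otimes\bar k=\bar k[x]$, and let $V=\bigoplus V_\chi$ be its space of linear forms. Let $G\subset\GL(V)$ be generated by the lifts and by $D(\bar k)$. By tameness $H$ acts faithfully on $\bar A_0=\bar k[P]$, so $G/D(\bar k)=H$.

\begin{claim}\label{criterion}
Let $N\subset G$ be a subgroup with image $H_0\subset H$, fixing a subgroup $\Xi'\subset\Xi$ pointwise. Suppose that $N$ acts on $\bar A'=\bigoplus_{\chi\in\Xi'}\bar A_\chi$ through a tame finite group $\Gamma$. If $(\bar A')^\Gamma$ is a polynomial ring, or if $\Xi'=\Xi$ and $\Gamma$ is abelian, then $S^{H_0}$ is toric.
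\end{claim}

To prove the claim we lift $\Gamma$ to $A'=\bigoplus_{\chi\in\Xi'}A_\chi$. Write $\gamma\in\Gamma$ as $\delta g$, with $\delta\in D(\bar k)$ and $g$ induced by a lift. The two factors commute on $\bar A'$. For a suitable power $q$ of $p$ we have $\gamma=\gamma^q=\delta^qg^q$ and $\delta^q\in D(k)$, so $\gamma$ lifts. Its graded lifts which induce an element of $H$ on $S$ differ by $\Hom(\Xi',1+\m)$, because each $A_\chi$ is torsion-free of rank one over the normal ring $S$. That group is uniquely $|\Gamma|$-divisible, so the lifts can be chosen to form an action.

In the first case put $A''=(A')^\Gamma$. In the second put $A''=A$, with the grading refined by the characters of $\Gamma$. In both cases $A''_0=S^{H_0}$, and $\gr A''$ is a polynomial ring over $k$ on homogeneous generators. Lift them to homogeneous elements of $A''$. As in \ref{graded}, their monomials of degree zero form a full chart of $S^{H_0}$. This proves the claim.

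Now let $h$ be a reflection, trivial modulo $\mathfrak p$. It acts trivially on $\gr(S/\mathfrak p)$, so it fixes pointwise a divisor of $\Spec\bar k[P]$. By tameness we can choose the homogeneous basis $x_i$ of $V$ so that a lift of $h$ permutes the lines $\bar kx_i$, by a permutation $\sigma$ fixing every index whose weight is fixed by $h$. Then $\sigma$ preserves $L$. It is determined by its action on $L$, since the $\nu_i$ are distinct.

If $\sigma=1$, then $h$ is an element of the torus $\mathbf T=\Spec\bar k[L]$ fixing a boundary divisor. So it has a lift which multiplies a single $x_i$ by a root of unity. We say that $h$ has type I.

If $\sigma\neq1$, no boundary divisor is fixed pointwise, for $\sigma$ would then fix some $\nu_i$ and its kernel. So the fixed locus in $\mathbf T$ has codimension one, and $\sigma$ is a reflection of $L$. Rescale the $x_i$ so that $(1,\dots,1)$ maps to a fixed point. Then the permutation matrix $\sigma$ lifts $h$. We say that $h$ has type II if all the weight spaces it moves are lines, and type III otherwise. The three types are stable under conjugation.

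\emph{Type I.} Let $N$ be generated by the diagonalizable pseudoreflections in $G$ which fix $\Xi$. The group $D(\bar k)$ contains no pseudoreflection, so their orders divide $|H|$. An element of $N\cap D(\bar k)$ therefore acts on each $V_\chi$ by a scalar matrix whose determinant is an $|H|$-th root of unity. Thus $N$ is finite and tame, and $\bar A^N$ is a polynomial ring by the Chevalley--Shephard--Todd theorem. Apply \ref{criterion} with $\Xi'=\Xi$.

\emph{Type II.} Let $W\subset H$ be generated by the reflections of type II. Its preimage in $G$ acts by scalars on the weight spaces of dimension at least two, so it consists of monomial matrices. Let $H_0$ be the kernel of the action of $W$ on $\Xi$. The preimage of $H_0$ is a closed group of diagonal matrices, so it has a finite subgroup mapping onto $H_0$. If $H_0\neq1$, the second case of \ref{criterion} applies.

Otherwise $W$ is a finite reflection group of $L$. Each of its reflections is conjugate to a generator. So the simple reflection with primitive root $\beta$ fixes pointwise a hypersurface $x^\beta=\text{const}$ of $\mathbf T$. The simple roots are independent, so $W$ has a fixed point in $\mathbf T$. After rescaling, $W$ lifts to a group $N$ of permutation matrices.

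Take $\Xi'=\Xi^W$, with preimage $L'\subset\Z^n$. The primitive roots in $L$ form a root system. For $a\in L'$, let $\bar a$ be $a$ minus its $W$-average. It is an integral weight, because $wa-a\in L$ for all $w$. For a $W$-orbit $O\subset\{1,\dots,n\}$, let $1_O$ be its characteristic vector and $\min_O$ the minimum of the coordinates in $O$. On the dominant chamber $\min_O$ is linear, since it equals the antidominant member of this orbit of linear forms.

If $\omega_j$ is a fundamental weight, then $w\omega_j-\omega_j\in L$. So its coordinates along each $O$ are congruent modulo $\Z$, and
$$b_j=\omega_j-\sum_O{\min}_O(\omega_j)\,1_O$$
lies in $L'\cap\N^n$. It follows that the elements $a\in L'\cap\N^n$ with $\bar a$ dominant form the free monoid on the $b_j$ and the $1_O$. Their orbit sums are a basis of $(\bar A')^N$. A product of orbit sums of generators is the orbit sum of their sum, plus terms lower in the dominance order. Hence $(\bar A')^N$ is a polynomial ring.

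\emph{Type III.} Suppose that $x_i,x_j$ have the same weight $\chi$, and that $\sigma$ takes them to $x_{i'},x_{j'}$ of weight $\chi'\neq\chi$. Then $e_i-e_j\in L$, so the line $(\sigma-1)L_\Q$ is spanned by $e_i-e_j-e_{i'}+e_{j'}$. If $\sigma$ moves an index $l$, then $\nu_l$ is non-zero on this line. Hence $\sigma=(i\,i')(j\,j')$. Also $\chi-\chi'$ has infinite order, since otherwise $e_i-e_{i'}$ would lie on the line.

Let $N$ be generated by all involutions in $G$ which exchange two planes $V_\chi,V_{\chi'}$, with $\chi-\chi'$ of infinite order, and are the identity on the other weight spaces. They are the edges of a graph on the planes, and $N$ is a direct product over its components. Taking commutators with $D(\bar k)$ shows that $N\cap D(\bar k)$ contains the torus $T'$ of scalars on the planes whose product along each component is $1$. The generators have determinant $1$ on each component, so the index of $T'$ in $N\cap D(\bar k)$ is a power of $2$. As $|H|$ is even, $N/T'$ is finite and tame.

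Let $\Xi'$ be the group of characters trivial on $T'$. The generators fix it, and $\bar A'=\bar A^{T'}$. It remains to show that a component with $m$ planes has polynomial invariants.

If $m=2$, the invariants of $T'$ are $\Sym(V_\chi\otimes V_{\chi'})/(\det)$. The generators act on $V_\chi\otimes V_{\chi'}$ as reflections fixing the quadric $\det$. This quadric has rank $4$, so it is not a quadratic form in invariant linear forms. It can therefore be taken as one of the basic invariants, and we are done.

If $m\geq3$, identify all the planes with one plane $\Pi$ along a spanning tree, so that $N\supset\mathfrak S_m$. Each generator is a transposition times a pair $(\gamma,\gamma^{-1})$. Let $\Delta\subset\GL(\Pi)$ be generated by these $\gamma$. The commutator of $(\gamma,\gamma^{-1},1,\dots)$ and $(\gamma',1,\gamma'^{-1},\dots)$ is $([\gamma,\gamma'],1,1,\dots)$, whence
$$N=\{(\gamma_i)\in\Delta^m:\gamma_1\cdots\gamma_m\in[\Delta,\Delta]\}\rtimes\mathfrak S_m.$$
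So the ring of invariants is $\bigoplus_\xi(C_\xi^{\otimes m})^{\mathfrak S_m}$, where $C_\xi\subset\Sym\Pi$ is the space of semi-invariants of $\Delta$ of character $\xi$.

The group $\Delta$ contains the scalars and acts on $\PP^1$ through a tame finite group. The quotient map is given by a pencil $\langle f,g\rangle$. By Riemann--Hurwitz it has at most three multiple fibres $l_i=u_i^{\epsilon_i}\in\langle f,g\rangle$. Comparing divisors, each non-zero $C_\xi$ is $u^c\,\bar k[f,g]_d$ for a unique $d$ and unique $0\leq c_i<\epsilon_i$. The invariants are therefore generated by the $U_i=u_i^{\otimes m}$ over
$$\bigoplus_d\big(\bar k[f,g]_d^{\otimes m}\big)^{\mathfrak S_m}.$$
This is the polynomial coordinate ring of $\Sym^m\PP^1=\PP^m$. In it the linear forms $U_i^{\epsilon_i}=l_i^{\otimes m}$ are independent, being at most three points of a rational normal curve. So the invariant ring, which has dimension $m+1$, has $m+1$ generators.
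\end{proof}

\begin{proposition}\label{canonical}
A scheme $X$ with linearly reductive quotient singularities has a small model.
\end{proposition}

\begin{proof}
Let $R$ be the strict henselization at $x\in X$, and take a local model over $R$. The ring $A^T$ is finite over $R$. Choosing one of its local factors, and using \ref{graded}, we get $R=S^H$ with $S$ toric and $H$ tame and faithful. By \ref{reflections} and induction on $|H|$, we may assume that $H$ has no reflections. Then $H$ acts freely in codimension one, and by \ref{unique} and \ref{cox} the stack $[\cS/H]$ is a small model of $\Spec R$.

Spread it out to an \'etale neighbourhood of $x$. Its non-regular locus is closed by quasi-excellence. This locus, and the components of codimension at most one of the complement of the distinguished open set, have closed images missing $x$. Removing them gives a small model near $x$. The local models glue by \ref{unique}.
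\end{proof}

\section{Resolution}

Let $X_n\to\dots\to X_0=X$ be a sequence of blow-ups with regular nowhere dense centres $C_i\subset X_i$. Define Cartier divisors $e_{ij}\subset X_i$, for $1\leq j\leq i$, as follows. The divisor $e_{i+1,i+1}$ is the exceptional divisor. For $j\leq i$, the divisor $e_{i+1,j}$ is the pullback of $e_{ij}$, minus the part of $e_{i+1,i+1}$ lying over the components of $C_i$ contained in $e_{ij}$.

Given a reduced divisor $B\subset X$, we call this a \emph{Hironaka sequence} for $(X,B)$ if:
\begin{itemize}
\item[(i)] $C_i$ lies over $\Sing X\cup B$, and $X_i$ is normally flat along $C_i$;
\item[(ii)] on each component of $C_i$, the $e_{ij}$ not containing it cut out an snc family;
\item[(iii)] $X_n$ is regular, and the $e_{nj}$ are an snc family whose union is the preimage of $\Sing X\cup B$.
\end{itemize}
If $X$ is closed in a regular scheme, blow up the same centres there. By induction the $e_{ij}$ are the traces of the strict transforms of the ambient exceptional divisors. Conditions (ii) and (iii) say that the $C_i$ and $X_n$ have normal crossings with those divisors. So a Hironaka sequence is an embedded resolution for every embedding.

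\begin{thm}\label{main}
\leavevmode
\begin{itemize}
\item[(a)] To each $X$ with diagonalizable quotient singularities one can assign a Hironaka sequence for $(X,\emptyset)$. For every regular morphism $X'\to X$, the sequence of $X'$ is the pullback of that of $X$, with empty blow-ups omitted.
\item[(b)] To each $X$ with linearly reductive quotient singularities one can assign a projective birational morphism $M(X)\to X$ with $M(X)$ regular. It is an isomorphism over the regular locus, and the preimage of $\Sing X$ is a simple normal crossings divisor. For every regular morphism $X'\to X$ there is a unique $X'$-isomorphism $M(X')\simeq M(X)\times_XX'$.
\end{itemize}
\end{thm}

\begin{cor}
A Noetherian algebraic stack which has a smooth atlas with linearly reductive quotient singularities admits a representable, proper, birational morphism from a regular stack.
\end{cor}

\begin{proof}
The isomorphisms in (b) are unique, so they form a descent datum.
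\end{proof}

\subsection{Step 1: Reduction to diagonalizable stabilizers}\label{step1}
Let $\pi:\cX\to X$ be a model with an snc family $E_1,\dots,E_r$. Let $\tilde\cX\to\cX$ be the $\Gm^r$-torsor trivializing the $\cO(E_i)$. It is a model of an affine $X$-scheme $\tilde X$, and on it $E_i$ is cut out by a function $t_i$.

For a geometric point of $\tilde\cX$ with stabilizer $K$, put
$$\iota=\big(\dim K,\ \text{order of }K/K^0_{\mathrm{red}}\big)\in\N^2,$$
ordered lexicographically. A proper closed subgroup scheme has smaller $\iota$.

\begin{claim}\label{centre}
The locus where $\iota$ is maximal is closed. With its reduced structure it is regular and transversal to the $E_i$. At each of its points, no non-zero normal vector is fixed by the stabilizer.
\end{claim}

\begin{proof}
Work \'etale locally near $z\in\tilde X$, with an $H$-torsor $[\Spec A/T]\to\tilde\cX$. We may assume that $\Spec A^T$ has one point $z'$ over $z$, with inertia group $H$. Let $\Delta\subset T$ be the common kernel of the degrees of the homogeneous elements of $A$ which are invertible over $z'$. After shrinking, all these degrees are degrees of units of $A$. Then every $T$-stabilizer is contained in $\Delta$.

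By \ref{fixed}, the fixed scheme of $\Delta$ is $F\times T/\Delta$, where $F\subset\Spec A^T$ is regular and contains $z'$. It is the locus of largest stabilizers, so $F$ is $H$-stable. Each stabilizer of $\tilde\cX$ is an extension of a subgroup of $H$ by a subgroup of $\Delta$. Both subgroups are full exactly at the points of $F\times T/\Delta$ over $F^H$, and $z'\in F^H$. So this is the locus where $\iota$ takes its local maximum. The assertions follow from \ref{fixed}, applied to $\Delta$ on $\Spec A$ and then to $H$ on $F$, since the $t_i$ are invariant.
\end{proof}

This locus is $\Gm^r$-stable, so it descends to a regular substack of $\cX$, with ideal $I$. Put
$$X^+=\Proj\bigoplus_j\pi_*I^j.$$
The algebra is finitely generated, so $X^+$ is the blow-up of $\pi_*I^d$ for some $d$. Let $E_{r+1}$ be the exceptional divisor of $\mathrm{Bl}_I\cX$. Let $\cX^+\subset\mathrm{Bl}_I\cX$ be the open set where $\pi_*I^d$ generates $\cO(-dE_{r+1})$. Taking invariants in the affine pieces of the Rees algebra shows that $\cX^+$ is a model of $X^+$. The pullbacks of the $E_i$, together with $E_{r+1}$, are an snc family on it.

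A point of $\tilde\cX^+$ on $E_{r+1}$ is a non-zero normal vector to the centre. By \ref{centre} its stabilizer is a proper subgroup of the previous one. The other stabilizers do not change. So the maximum of $\iota$ drops.

Start with the small model of \ref{canonical} and $r=0$, and repeat until $\tilde\cX$ has trivial stabilizers. Call the resulting scheme $X^\flat$. The stack $\tilde\cX$ is now an affine $X^\flat$-scheme, and $X^\flat$ is its quotient by $\Gm^r$.

The small model is trivial over the regular locus, by \ref{unique}, so all centres lie over $\Sing X$. Away from their images the original stabilizers are trivial, so $X$ is regular there. Hence the preimage $B\subset X^\flat$ of $\Sing X$ is the union of the exceptional divisors, and it is the image of $\bigcup E_i$. By \ref{graded} it is locally defined by monomials in a chart.

Call $(X,B)$ a \emph{toric pair} if $X$ has an \'etale cover with charts in which $B$ is the preimage of a union of toric divisors.

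\begin{summary}\label{summ}
There is a composite of blow-ups $X^\flat\to X$, an isomorphism over the regular locus, such that $X^\flat$ and the preimage $B$ of $\Sing X$ form a toric pair. It commutes with regular morphisms.
\end{summary}

For the last assertion, note that the small model, the invariant $\iota$ and the sheaves $\pi_*I^j$ commute with regular base change. A step whose centre has empty preimage only adds an empty divisor, and this does not affect $\iota$.

\subsection{Step 2: Resolution of toric pairs}\label{step2}
We use the following form of resolution in characteristic zero.

\begin{fact}[\cite{BM2}; \cite{BMT}, Theorems 1.1, 1.3, 6.1 and Addendum]\label{zero}
To each normal $\Q$-scheme of finite type with a reduced divisor $B$ one can assign a Hironaka sequence, compatibly with smooth morphisms up to omission of empty blow-ups.
\end{fact}

One first applies the strong desingularization of Bierstone and Milman. One then resolves the marked ideal given by the pullback of the ideal of $B$, with mark $1$ and with the exceptional divisors as boundary.

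Let $Y$ be a finite disjoint union of schemes $\Spec\Z[P]$, and $B_Y$ a union of toric divisors. Apply \ref{zero} to $Y_\Q$. By functoriality the centres are torus invariant, so they are disjoint unions of smooth orbit closures. The sequence is therefore the generic fibre of a sequence $\mathcal F(Y)$ of monomial blow-ups over $\Z$.

Each $Y_i$ is covered by schemes $\Spec\Z[P']$, where $P\subset P'\subset P^\gp$ and $P'$ need not be saturated. In such a piece the centre is empty, or is $\Spec\Z[F]$ for a face $F$ of $P'$. We have $F\simeq\N^a\times\Z^b$, because $\Q[F]$ is regular.

\begin{lemma}\label{pullback}
If $f:U\to Y$ is a chart, then $f^*\mathcal F(Y)$ is a Hironaka sequence for $(U,f^{-1}B_Y)$.
\end{lemma}

\begin{proof}
Let $I\subset\Z[P']$ be the ideal of a centre. By \ref{tor}, applied to $\Z[P']/I^j$, the formation of $I^j$ commutes with pullback along $f$. So do the blow-up and the modules $I^j/I^{j+1}$.

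The face $F_0=F\cap P$ of $P$ is a chart of $U_0=f^{-1}(\Spec\Z[F_0])$. Since $P$ is saturated, $F_0^\gp$ is a direct summand of $P^\gp$, hence of $F^\gp$. So the pullback of the centre is log smooth over $U_0$, and by \ref{kato} it has $F$ as a chart. It is therefore regular, and the coordinates of $\N^a$ define an snc family on it.

The $e_{ij}$ are locally cut out by monomials. By (ii) over $\Q$, those not containing the centre restrict to units of $F$ or, up to units, to distinct coordinates. This gives (ii) on $U$. The same argument with $F=P'$ on the last scheme gives regularity and the snc condition in (iii). The assertions about $\Sing U$ hold because, on $U$ as on $Y_\Q$, the singular strata are those where $\bar P$ is not free.

Finally, $(I^j/I^{j+1})\otimes\Q$ is graded and projective over $\Q[F]$, so it has a homogeneous basis. Its graded pieces have dimension at most one, so this basis can be taken to consist of monomials. It is then a basis of $I^j/I^{j+1}$ over $\Z[F]$. This gives normal flatness.
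\end{proof}

\begin{proposition}\label{twocharts}
Let $S$ be a local ring and $f,g:\Spec S\to Y$ two charts with $f^{-1}B_Y=g^{-1}B_Y$. There are smooth morphisms $\varphi,\psi:W\to Y$ with $\varphi^{-1}B_Y=\psi^{-1}B_Y$, and a morphism $w:\Spec S\to W$, such that $f=\varphi w$ and $g=\psi w$.
\end{proposition}

\begin{proof}
By \eqref{factor}, at the cost of multiplying $W$ by two tori, it suffices to treat two full charts $\alpha:P\to S$ and $\alpha':P'\to S$. Their Cox stacks are isomorphic over $S$, by \ref{unique} and \ref{cox}.

The coordinates $x'_i$ are sections of line bundles. Identifying these bundles with shifts of the Cox ring $A$ of $\alpha$ turns the $x_i'$ into homogeneous elements $y_i\in A$. They form a regular sequence cutting out the reduced closed point of $\cS$, so they give a basis of $\n/\n^2$. If $x'_i$ defines a component of $f^{-1}B_Y$, then $y_i$ is a multiple of some $x_j$ by a unit of $S$. We can therefore renumber so that $\deg y_i=\deg x_i$ for all $i$, and $y_i\in S^*x_i$ for the indices of the components of $f^{-1}B_Y$.

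Both $P^\gp$ and $P'^\gp$ are the lattice of relations among these degrees in $\Pic\cS$. So $P'=P$. Comparing the two trivializations of the corresponding products of line bundles gives
$$\alpha'(a)=u(a)\,y^a,\qquad u\in\Hom(P^\gp,S^*).$$
Here $u$ is an $S$-point of the torus acting on $\Spec\Z[P]$. Multiplying $W$ by this torus, we may assume that $u=1$.

Write $y_i=\sum_ac_{ia}x^a$, a finite sum with $c_{ia}\in S$, $a\neq0$ and $\deg x^a=\deg x_i$. For the boundary indices use the single term $x_i$. Take an indeterminate $t_{ia}$ for each term. Let $\delta$ be the determinant of the linear part of the substitution
$$x_i\longmapsto\sum_at_{ia}x^a,$$
and put $\Lambda=\Z[t_{ia},\delta^{-1}]$. The substitution preserves degrees, so it gives an endomorphism $\theta$ of $\Spec\Lambda[P]$ over $\Lambda$. It is invertible on $\Lambda[[x]]$, hence on the degree zero part $\Lambda[[P]]$, and there it preserves the ideals of the boundary divisors.

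So there is an open neighbourhood $W$ of the vertex section $\Spec\Lambda$ on which $\theta$ is \'etale and the boundary equals its own preimage. Let $\varphi:W\to\Spec\Z[P]$ be the projection, and let $\psi$ be $\theta$ followed by the projection. Both are smooth. The chart $\alpha$ and the values $t_{ia}=c_{ia}$ define $w$. It lands in $W$ because it maps the closed point into the vertex section.
\end{proof}

\begin{lemma}\label{independent}
Two charts $f,g:U\to Y$ with $f^{-1}B_Y=g^{-1}B_Y$ satisfy $f^*\mathcal F(Y)=g^*\mathcal F(Y)$, step by step and including the empty steps.
\end{lemma}

\begin{proof}
This can be checked on the local rings of $U$. By \ref{twocharts} it suffices to show that $\varphi^*\mathcal F(Y)=\psi^*\mathcal F(Y)$.

The maps $(\varphi,\mathrm{id})$ and $(\psi,\mathrm{id})$ from $W\sqcup Y$ to $Y$ are smooth surjections. Over $\Q$, both pull $\mathcal F(Y)$ back to the sequence which \ref{zero} assigns to $(W\sqcup Y)_\Q$, with no step omitted. So the equality holds on $W_\Q$. The centres on $W$ are flat over $\Z$, so they are the closures of their generic fibres. The equality on $W$ follows by induction on the step.
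\end{proof}

\begin{proof}[Proof of \ref{main}]
Let $(X,B)$ be a toric pair. Choose an \'etale cover $U\to X$ with a chart $f:U\to Y$ such that $f^{-1}B_Y$ is the preimage of $B$. By \ref{independent}, applied on $U\times_XU$, the sequence $f^*\mathcal F(Y)$ descends to $X$. By \ref{pullback} it is a Hironaka sequence. Omit its empty steps.

Given a second choice $U'\to Y'$, the sequence $\mathcal F(Y\sqcup Y')$ restricts to $\mathcal F(Y)$ and to $\mathcal F(Y')$ up to empty steps. So \ref{independent}, applied on $U\times_XU'$, shows that the result does not depend on the choice. It commutes with regular morphisms because they pull charts back to charts.

If $X$ has diagonalizable quotient singularities, then $(X,\emptyset)$ is a toric pair by \ref{graded}. This proves (a). For (b), let $M(X)$ be the last term of the sequence of the pair $(X^\flat,B)$ of \ref{summ}, and note that $\Sing X^\flat\subset B$. The isomorphism in (b) is unique because $M(X')$ is reduced, and is separated and birational over $X'$.
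\end{proof}

\section{Regular centres for non-abelian groups}

In this section $k=\overline{\mathbf F}_p$, and $H=\langle\sigma\rangle$ is cyclic of order $\ell\geq3$ prime to $p$.

\begin{sthm}\label{universal}
Let $Z$ be a projective variety over $k$. There are a tame group $G$, with an abelian normal subgroup of index $\ell$, and a representation $U$ of $G$, with the following property. If $U/G$ is resolved by a sequence of blow-ups whose centres are regular and stable under the centralizer of $G$ in $\GL(U)$, then there is a birational morphism from a smooth projective variety to $Z$.
\end{sthm}

The centres of an \'etale-functorial sequence are stable under all automorphisms, so this implies the statement in the introduction. We will find a model of $Z$ as a component of the fixed locus of $\Gm$ on the blow-up of the origin of $U/G$, and then force the resolution to begin with that blow-up. We may assume that $\dim Z>0$ and that $Z\subset\PP^d$ lies in no coordinate hyperplane.

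\subsection{Base loci of invariant sections}

\begin{lemma}\label{base}
There are a projective toric variety $Y$, on which $H$ acts by toric automorphisms, and line bundles $L_1,\dots,L_s$, with $H$-linearizations permuting the monomials, with the following property. The common zero locus $\Sigma$ of their invariant sections has an irreducible component $Z'$, whose $H$-translates are distinct, with a birational morphism $Z'\to Z$.
\end{lemma}

\begin{proof}
We first break up the equations of $Z$, as is usual in universality theorems. The variety $Z$ is a geometric component of its image in $\PP^d_{\mathbf F_p}$. Write the equations of this image as sums of monomials, with repetitions. Splitting them if necessary, assume that no proper partial sum vanishes on $Z$. Adjoin the partial sums and the constant $-1$ as new invertible coordinates. Impose on the latter only that its square is $1$; this adds at most further components. All equations are now monomial relations or have the form $1+u+v=0$, with $u,v$ Laurent monomials.

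Choose generators $t$ of the character lattice which are non-constant on $Z$, and for each adjoin a coordinate $t'$ with $1+t+t'=0$. We conclude that $Z$ is birational to a component of a scheme
\begin{equation}\label{system}
1+u_j+v_j=0\quad(1\leq j\leq J),\qquad\chi_1=\dots=\chi_e=1,
\end{equation}
in the torus with coordinates $u_j,v_j$. Here the $\chi_c$ are characters, and the map to $\PP^d$ is given by characters.

Let $Y_0=(\PP^{\ell-1})^{J+2}$, with coordinates $x_{ji}$ $(1\leq j\leq J)$, $y_i$ and $z_i$, where $i\in\Z/\ell$ and $\sigma$ shifts $i$. Let $O$ be the orbit on which exactly $x_{j0},x_{j1},x_{j2},y_0,y_1,z_0$ are non-zero. It has codimension at least two, and its translates are distinct. Put $u_j=x_{j1}/x_{j0}$ and $v_j=x_{j2}/x_{j0}$. Since $(\sigma-1)\Z^\ell$ is the lattice of vectors with sum zero, $\chi_c=\sigma(\mu_c)/\mu_c$ for some monomial $\mu_c$ in the $x_{ji}$.

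Consider the monomials $m=x_{j0}$, $y_0$ and $y_0\mu_c$. Choose a projective, simplicial, $H$-equivariant toric modification $Y\to Y_0$ such that:
\begin{itemize}
\item the translates of each $m$ generate a line bundle, and the map to $\PP^d$ is a morphism;
\item the fan has a cone $\tau$ of full dimension in the cone of $O$, whose rays lie in the relative interior of that cone;
\item along these rays $y_2,\dots,y_{\ell-1}$ have larger order than all the $\mu_c$.
\end{itemize}
Such a fan is obtained by cutting along finitely many hyperplanes and their translates, and subdividing barycentrically. The orbit $O_\tau$ maps isomorphically to $O$.

The translates of $m$ are the only lattice points of their convex hull, which projects bijectively onto a standard simplex. So the invariant sections of the corresponding line bundle are the multiples of $\sum_i\sigma^i(m)$. On $O_\tau$ these sections restrict, up to units, to
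$$1+u_j+v_j,\qquad1+y_1/y_0,\qquad1+\chi_cy_1/y_0.$$

For each ray of $\tau$, take also a Cartier multiple of the sum of the translates of its divisor. This sum is exceptional over $Y_0$, so its line bundle has only the canonical section. In the affine piece of $\tau$ these sections cut out $O_\tau$. In that piece $\Sigma$ is therefore the set \eqref{system}, placed in $O_\tau$ with $y_1=-y_0$. Let $Z'$ be the closure of the component corresponding to $Z$.
\end{proof}

Let $Z''$ be the image of $Z'$ in $Y/H$. The map $Z'\to Z''$ is finite and birational.

\subsection{The first blow-up}

\begin{lemma}\label{component}
There are a group $G$ as in \ref{universal} and a representation $V$ with $V^G=0$, with the following property. For every $N\geq1$, some one-parameter subgroup of $\GL(V^N)$ centralizing $G$ has $Z''$ as an irreducible component of its fixed locus on the blow-up of $V^N/G$ at the origin.
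\end{lemma}

\begin{proof}
Let $\mathcal N$ be the line bundle of a large and divisible multiple of an ample $H$-invariant toric divisor. Then $H^0(\mathcal N)^H$ embeds $Y/H$, and its symmetric square maps onto $H^0(\mathcal N^2)^H$. Moreover the invariant sections generate each $\mathcal N^2\otimes L_i^{-1}$ wherever $H$ acts freely. The ring
$$\bigoplus_{b\geq|c_1|+\dots+|c_s|}H^0\Big(Y,\ \mathcal N^b\otimes\bigotimes_i(\mathcal N\otimes L_i^{-1})^{c_i}\Big)$$
is $k[P]$, for a toric monoid $P$ without units on which $H$ acts. Give a summand the weight $4b+\sum c_i$, and put $R=k[P]^H$. The pieces of positive weight less than $6$ are
$$R_3=\bigoplus_iH^0(L_i)^H,\qquad R_4=H^0(\mathcal N)^H,\qquad R_5=\bigoplus_iH^0(\mathcal N^2\otimes L_i^{-1})^H.$$

Take an $H$-stable finite generating set of the dual monoid of $P$, and list each member twice. This embeds $P^\gp$ in $\Z^n$ as a direct summand containing no basis vector, with $P=P^\gp\cap\N^n$ and with $H$ permuting the coordinates. Put $V=\mathbf A^n$. Then $k[P]=k[V]^D$ for a subtorus $D\subset\Gm^n$. Our weight lies in the interior of the dual cone, so it is induced by positive $H$-invariant rational weights on the coordinates.

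Let $G=D[r]\rtimes H$, with $r$ prime to $p$. For large $r$ no coordinate is invariant under $D[r]$, and every $D[r]$-invariant monomial of weight at most $5$ is $D$-invariant. On $V^N$ use our weights on the first summand and weight $6$ on the others. Clearing denominators gives a one-parameter subgroup. The ring $R'=k[V^N]^G$ contains $R$ and agrees with it in weights at most $5$.

Let $\m\subset R'$ be the ideal of the origin. The fixed locus in the blow-up lies in the exceptional divisor $\Proj\gr_\m R'$. It is the disjoint union of the intersections of this divisor with the projective spaces of the weight spaces of $\m/\m^2$. Let $\Phi\subset\PP(R_4)$ be the piece of weight $4$.

The homogeneous relations among elements of $R_4$ hold in $\gr_\m R'$, so $\Phi\subset Y/H$. For $f\in H^0(L_i)^H$ and $g\in H^0(\mathcal N^2\otimes L_i^{-1})^H$, the product $fg$ equals a quadratic form in $R_4$. This form vanishes on $\Phi$, because the coordinate $f$ does. So $\Phi\subset\Sigma/H$ over the locus where $H$ acts freely.

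Conversely, let $y\in\Sigma$. Evaluating sections at $y$ gives a point of $\Spec k[P]$, which we lift to the first summand of $V^N$. The elements of $R_3$ vanish there, and those of $R_4$ do not all vanish. So the orbit of this point under the one-parameter subgroup tends, in the blow-up, to the image of $y$ in $\PP(R_4)$. Thus $\Sigma/H\subset\Phi$, and $Z''$ is a component of $\Phi$.
\end{proof}

\begin{lemma}\label{forced}
For large $N$, the origin is the only non-empty regular closed subscheme of $V^N/G$ which is stable under $\GL_N$.
\end{lemma}

\begin{proof}
Let $C$ be another one. It is a cone, so its coordinate ring is generated by homogeneous lifts of its cotangent space $T^*$ at the origin. Take $v\neq0$ over a point of $C$, and a linear form which vanishes nowhere on $Gv$. The product of its translates is an invariant of degree $|G|$, non-zero on $C$. So $T^*$ has a non-zero piece of some degree $e\leq|G|$ prime to $p$. Since $V^G=0$, we have $e\geq2$.

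This piece is a polynomial representation of $\GL_N$ of degree $e$. It has a weight with at least two non-zero entries. Indeed, if $\xi$ has weight $(e,0,\dots,0)$, the root operators satisfy $E_{12}E_{21}\xi=e\xi$, so $E_{21}\xi\neq0$. For $N\geq2|G|$, permuting the entries gives at least $\binom N2$ distinct weights. Hence
$$\binom N2\leq\dim T^*=\dim C\leq N\dim V,$$
which fails for large $N$.
\end{proof}

\begin{proof}[Proof of \ref{universal}]
Take $U=V^N$ with $N$ large, and let $X_n\to\dots\to X_0=U/G$ be a resolution as in the statement, with non-empty centres $C_i$. By \ref{forced}, $X_1$ is the blow-up of the origin. By \ref{component}, $Z_1=Z''$ is a component of the fixed locus of $\Gm$ on $X_1$.

Take strict transforms $Z_i\subset X_i$ until either $Z_i\subset C_i$ or $i=n$. At that stage $X_i\to X_1$ is an isomorphism near the generic point of $Z_i$. So $Z_i$ is a component of the fixed locus of $\Gm$ on the regular scheme $C_i$, or on $X_n$. By \ref{fixed} it is smooth. It is projective and birational over $Z''$. Being normal, it maps birationally to $Z'$, and hence to $Z$.
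\end{proof}

\end{document}
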